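\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsbsy}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bS}{{\boldsymbol S}}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\OL}{{\rm OL}}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bl}{\blacksquare}

\newtheorem{thm}{\hspace{\parindent}Theorem}[section]
\newtheorem{lem}[thm]{\hspace{\parindent}Lemma}

\begin{document}

\title{Functions of perturbed operators and best approximation}
\author{Claude}
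\date{Autonomous unpublished manuscript}
\maketitle

\footnotesize

\noindent
{\bf Abstract.}
We describe the operator modulus of continuity $\Omega_f$ of an arbitrary continuous real function $f$ on $\R$ in terms of scalar approximation. Let $\E_\s(f)$ be the largest error, over all $N$, of best uniform approximation of bounded $1$-Lipschitz functions of the mean $(f(x_1)+\dots+f(x_N))/N$ by functions with spectrum in the $\ell^1$ ball of radius $\s$. We prove that $\E_\s(f)$ and $\Omega_f(1/\s)$ agree up to absolute constants. Thus $f$ preserves trace class perturbations if and only if $\s\E_\s(f)$ is bounded. For bounded $f$ in $B^1_{\infty1}$ we obtain the exact formula $\|f\|_\OL=\frac2\pi\lim\s\E_\s(f)$. We also prove that for every continuous function of any number of commuting unitary matrices, the least error with which $n$ quantum queries determine a matrix element of $f(U)$ is equivalent to the operator modulus of continuity at $1/n$.

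\medskip

\noindent
{\bf R\'esum\'e.}
{\bf Fonctions d'op\'erateurs perturb\'es et meilleure approximation.}
Nous d\'ecrivons le module de continuit\'e op\'eratoriel d'une fonction continue quelconque, \`a des constantes absolues pr\`es, au moyen d'un probl\`eme scalaire d'approximation uniforme. Pour les fonctions r\'eguli\`eres, ce probl\`eme donne exactement la constante de Lipschitz op\'eratorielle. Le m\^eme module d\'etermine l'erreur optimale des algorithmes quantiques qui estiment un coefficient de $f(U)$.

\normalsize

\medskip

\begin{center}
{\bf\large Version fran\c caise abr\'eg\'ee}
\end{center}

\medskip

Soit $f$ une fonction r\'eelle continue sur $\R$. On note $\Omega_f(\delta)$ la borne sup\'erieure de $\|f(A)-f(B)\|$ pour $A$ et $B$ autoadjoints tels que $\|A-B\|\le\delta$. Approchons les fonctions $h\big((f(x_1)+\dots+f(x_N))/N\big)$, o\`u $h$ est born\'ee et $1$-lipschitzienne, par des fonctions \`a spectre dans $\{\xi:\sum|\xi_j|\le\s\}$. Si $\E_\s(f)$ d\'esigne la borne sup\'erieure, en $N$ et en $h$, de l'erreur de meilleure approximation uniforme, alors
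$$
\tfrac16\,\Omega_f(1/\s)\le\E_\s(f)\le\const\Omega_f(1/\s).
$$
De plus, $\s\E_\s(f)$ tend vers $\frac\pi2\|f\|_\OL$ si $f$ est born\'ee et appartient \`a $B^1_{\infty1}$. La minoration repose sur l'in\'egalit\'e de Bernstein, la majoration sur un algorithme quantique, et le calcul de la limite sur une construction dans l'espace de Fock.

\begin{center}
------------------------------
\end{center}

\section{\bf Introduction}

This note is concerned with the size of $f(A)-f(B)$ for an individual continuous function $f:\R\to\R$. It is measured by the {\it operator modulus of continuity} and the {\it operator Lipschitz seminorm},
$$
\Omega_f(\delta)\df\sup\big\{\|f(A)-f(B)\|:~\|A-B\|\le\delta\big\},\qquad
\|f\|_\OL\df\sup_{\delta>0}\frac{\Omega_f(\delta)}\delta .
$$
Here $A$ and $B$ are Hermitian matrices of any size; bounded self-adjoint operators give the same supremum, by strong approximation. Clearly, $\Omega_f$ is subadditive.

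Farforovskaya \cite{F} found a Lipschitz function that does not preserve perturbations of trace class $\bS_1$. Nazarov and Peller \cite{NP} showed that a Lipschitz function turns a rank one perturbation into one of class $\bS_{1,\infty}$, and asked whether the same holds for all trace class perturbations. Caspers, Potapov, Sukochev and Zanin \cite{CPSZ} proved that it does. The Lipschitz estimate in $\bS_p$, $1<p<\infty$, is due to Potapov and Sukochev \cite{PS}.

In the trace norm and in the operator norm the answer depends on $f$ in a finer way. Peller \cite{P1}, \cite{P2} proved that functions in the Besov class $B^1_{\infty1}$ are operator Lipschitz, and that operator Lipschitz functions are locally in $B^1_{11}$. Aleksandrov and Peller \cite{AP1} bounded $\Omega_f(\delta)$ by $\const\delta\int_\delta^\infty\omega_f(t)t^{-2}dt$, where $\omega_f$ is the usual modulus of continuity. However, $\omega_f$ does not determine the order of $\Omega_f$: for $|x|$ on $[-1,1]$ this order is $\delta\log\log(1/\delta)$, see \cite{AP2}. The known two-sided descriptions use Schur multipliers; we refer to the survey \cite{AP3}.

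We show that $\Omega_f$ is determined by a classical problem of approximation of scalar functions, provided that the number of variables is allowed to grow.

Denote by $\B_\s^N$ the space of bounded continuous functions on $\R^N$ whose Fourier transform is supported in $\{\xi:|\xi_1|+\dots+|\xi_N|\le\s\}$. Recall that these are the restrictions of the entire functions $G$ such that
\begin{equation}\label{PW}
|G(z)|\le\const\exp\big(\s\max_j|\im z_j|\big),
\end{equation}
and that the constant can then be taken to be $\|G\|_\infty$. By Bernstein's inequality $\|\partial_jG\|_\infty\le\s\|G\|_\infty$, closed balls of $\B_\s^N$ are compact with respect to locally uniform convergence. Put
$$
f_N(x)\df\frac{f(x_1)+\dots+f(x_N)}N,\qquad
\E_\s(f)\df\sup_{N\ge1}\,\sup_h\,\dist_{L^\infty}\big(h\circ f_N,\B_\s^N\big).
$$
{\it Throughout the note $h$ ranges over the bounded real functions on $\R$ with Lipschitz constant at most $1$.} If only $N=1$ is allowed, the theorems of Jackson and Bernstein show that this quantity is equivalent to $\omega_f(1/\s)$. We shall see that the supremum over $N$ replaces $\omega_f$ with $\Omega_f$.

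The approximants come from a quantum algorithm. Drucker and de Wolf \cite{DW} obtained the classical Jackson theorem in such a way. Our main tool is the tightness of the adversary bound, due to Reichardt \cite{R}, simplified in \cite{LMRSS}, and extended to arbitrary unitary oracles by Belovs \cite{B}. It was applied to quantum signal processing in \cite{L}. The idea of expressing a minimax error through a modulus of continuity, and of attaining it by a sequence of tests, goes back to Donoho and Liu \cite{DL} in classical statistics.

Note that lower bounds for quantum computation of matrix functions in terms of scalar differences of $f$ are given in \cite[Theorem 73]{GSLW}. For sparse matrices, a different model of access, Montanaro and Shao \cite{MS} estimated the cost of finding an entry of $f(A)$ within $\e$; their upper and lower bounds differ by a factor of about $1/\e$. Nested means are treated, up to logarithmic factors, in \cite{BHSW}.

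\section{\bf Main results}

All constants denoted by $\const$ in the statements below are absolute.

\begin{thm}\label{main}
Let $f$ be a continuous real function on $\R$ and let $\s>0$. Then
$$
\tfrac16\,\Omega_f(1/\s)\le\E_\s(f)\le\const\Omega_f(1/\s).
$$
\end{thm}

Conditions (i) and (ii) of the next theorem are known to be equivalent, see \cite[\S\,3.6]{AP3}. The theorem is therefore a consequence of Theorem \ref{main}.

\begin{thm}\label{OL}
For a continuous real function $f$ on $\R$ the following are equivalent:

{\em(i)} $\|f\|_\OL<\infty$;

{\em(ii)} $f(A)-f(B)\in\bS_1$ for all, possibly unbounded, self-adjoint $A$ and $B$ with $A-B\in\bS_1$;

{\em(iii)} $\sup_{\s>0}\s\E_\s(f)<\infty$.
\end{thm}

The approximation problem also gives the exact value of $\|f\|_\OL$.

\begin{thm}\label{sharp}
For every continuous real function $f$ we have $\liminf_{\s\to\infty}\s\E_\s(f)\ge\frac\pi2\|f\|_\OL$. If $f$ is a limit, in the seminorm $\|\cdot\|_\OL$, of real functions in $\bigcup_\tau\B_\tau^1$, then
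$$
\lim_{\s\to\infty}\s\E_\s(f)=\frac\pi2\,\|f\|_\OL .
$$
\end{thm}

By \cite{P2}, the last formula applies to all bounded real functions in $B^1_{\infty1}$. Let $k_\tau$ be the Fej\'er kernel. Convolution with $k_\tau$ does not increase $\|\cdot\|_\OL$, and this seminorm is lower semicontinuous under pointwise convergence. Hence, for {\it every} bounded continuous real $f$,
$$
\|f\|_\OL=\frac2\pi\lim_{\tau\to\infty}\lim_{\s\to\infty}\s\E_\s(f*k_\tau).
$$

We derive the upper estimate in Theorem \ref{main} from a result on functions of any number of commuting operators. Let $\fF$ be a nonempty closed subset of $\T^d$ and let $f\in C(\fF)$ be real. By a {\it tuple} we mean a family $U=(U_1,\dots,U_d)$ of commuting unitary matrices with joint spectrum in $\fF$. Put $O_U\df U_1\oplus\dots\oplus U_d$ and
$$
\Omega_{f,\fF}(\delta)\df\sup\big\{\|f(U)-f(V)\|:~\max_j\|U_j-V_j\|\le\delta\big\}.
$$

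A {\it query} to $U$ is the operator $\mathcal O_U=I\oplus(O_U\otimes I)\oplus(O_U^*\otimes I)$ on a finite-dimensional space. A {\it quantum algorithm with $n$ queries} consists of a unit vector $e$, unitary operators $W_1,\dots,W_n$, an orthonormal basis $\{e_k\}$ and real numbers $y_k$, none of which depends on $U$. Its output is $y_k$ with probability
$$
p_k(U)=\big|(W_n\mathcal O_U\cdots W_1\mathcal O_Ue,e_k)\big|^2 .
$$
We use the standard fact that algorithms can be run in succession, each chosen according to the previous outputs, and that the numbers of queries then add up. The {\it error} of an algorithm for a real function $\f$ of $U$ is $\sup_U\sum_kp_k(U)|y_k-\f(U)|$.

Given a unit vector $\psi\in\C^N$, consider the infimum of the errors of algorithms with $n$ queries for the function $\f(U)=(f(U)\psi,\psi)$ of tuples on $\C^N$. Let $Q_n(f)$ be the supremum of these infima over $N$ and $\psi$.

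\begin{thm}\label{Q}
For all $d$, $\fF$, $f$ as above and all $n\ge1$,
$$
\tfrac1{16}\,\Omega_{f,\fF}(1/n)\le Q_n(f)\le\const\Omega_{f,\fF}(1/n).
$$
\end{thm}

In particular, the rate $O(1/n)$, known as the Heisenberg limit, is attainable precisely for operator Lipschitz functions. For $d=1$ the same rate appears in three other problems.

\begin{thm}\label{circle}
Let $f\in C(\T)$ be real. Each of the following quantities is equivalent to $\Omega_{f,\T}(1/n)$, with absolute constants:

{\em(i)} the supremum $E_n$, over $N$ and $h$, of the distance in $C(\T^N)$ from $h\circ f_N$ to the trigonometric polynomials of total degree at most $n$;

{\em(ii)} the supremum $T_n$, over $N$, of the optimal error of algorithms with $n$ queries for $N^{-1}\operatorname{trace}f(U)$, where $U$ is an $N\times N$ unitary matrix;

{\em(iii)} in the case $f(z)=g(\re z)$, the supremum $S_n$, over $N$ and $M$, of the optimal error of algorithms with $n$ queries to $\operatorname{diag}\{b_{jk}\}$ for
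$$
\frac1N\sum_{j=1}^Ng\Big(\frac1M\sum_{k=1}^Mb_{jk}\Big),\qquad b_{jk}=\pm1 .
$$
\end{thm}

For example, {\it if $g(t)=|t|$, then $E_n$, $T_n$ and $S_n$ have exact order $n^{-1}\log\log n$}. This follows from the two-sided estimate for $|x|$ in \cite[\S\,6]{AP2}, because the maps $U\mapsto\re U$ and $A\mapsto A+{\rm i}(I-A^2)^{1/2}$, $\|A\|\le\frac12$, are Lipschitz in the operator norm.

We begin the proofs with two lemmas, in which $\Omega=\Omega_{f,\fF}$. The first is a version of the usual passage from differences to commutators, cf.\ \cite[\S\,10]{AP1}.

\begin{lem}\label{com}
Let $U$ and $V$ be tuples, let $X$ be a matrix of the appropriate size, and let $\delta>0$. Then
$$
\|f(U)X-Xf(V)\|\le2\,\Omega(\delta)\max\Big\{\|X\|,~\delta^{-1}\max_j\|U_jX-XV_j\|\Big\}.
$$
\end{lem}

{\bf Proof.} By homogeneity, let the maximum be $1$. Put $W=U\oplus V$ and
$Y=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. Since $V_jX^*-X^*U_j=V_j(U_jX-XV_j)^*U_j$, we have $\|W_jY-YW_j\|\le\delta$. Therefore the function
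$$
\Phi(t)=e^{{\rm i}tY}f(W)e^{-{\rm i}tY}=f\big(e^{{\rm i}tY}We^{-{\rm i}tY}\big)
$$
satisfies $\|\Phi(\frac12)-\Phi(-\frac12)\|\le\Omega(\delta)$. As $\|Y\|\le1$, we have $\|\Phi'''(t)\|\le4\|\Phi'(0)\|$, and Taylor's formula gives $\|\Phi(\frac12)-\Phi(-\frac12)-\Phi'(0)\|\le\frac16\|\Phi'(0)\|$. Thus $\|\Phi'(0)\|\le2\Omega(\delta)$. Finally, $f(U)X-Xf(V)$ is a corner of ${\rm i}\Phi'(0)$. $\bl$

\medskip

Taking $X=I$, we see that
\begin{equation}\label{dbl}
\Omega(t\delta)\le2t\,\Omega(\delta),\qquad t\ge1.
\end{equation}

\begin{lem}\label{test}
Let $\f(U)=(f(U)\psi,\psi)$, where $\psi\in\C^N$ is a unit vector. Let $m$ be a positive integer, $c\in\R$, and $\gamma>2\Omega(1/m)$. Suppose that $\X$ and $\Y$ are finite sets of tuples on $\C^N$ such that $\f\ge c+\gamma$ on $\X$ and $\f\le c$ on $\Y$. Then there is an algorithm with $8m$ queries which, for every input in $\X\cup\Y$, names the set containing it with probability at least $3/4$.
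\end{lem}

{\bf Proof.} We may suppose that both sets are nonempty. Step 1 estimates the adversary bound. Steps 2 and 3 follow \cite{R}, \cite{LMRSS} and \cite{B}; they are included for completeness.

{\it Step 1.} For a scalar matrix $\Gamma=\{\Gamma_{UV}\}_{U\in\X,V\in\Y}$, let $\Delta(\Gamma)$ be the norm of the block matrix $\{\Gamma_{UV}(O_U-O_V)\}$. We claim that
\begin{equation}\label{adv}
\|\Gamma\|\le m\,\Delta(\Gamma).
\end{equation}
Put ${\bf U}=\bigoplus_{U\in\X}U$, ${\bf V}=\bigoplus_{V\in\Y}V$ and $X=\Gamma\otimes I$. Then $\Delta(\Gamma)=\max_j\|{\bf U}_jX-X{\bf V}_j\|$. Choose unit vectors $\alpha$, $\beta$ with $\Gamma\beta=\|\Gamma\|\alpha$ and $\Gamma^*\alpha=\|\Gamma\|\beta$. We have
$$
\big((f({\bf U})X-Xf({\bf V}))\,\beta\otimes\psi,\alpha\otimes\psi\big)
=\|\Gamma\|\Big(\sum_U|\alpha_U|^2\f(U)-\sum_V|\beta_V|^2\f(V)\Big)\ge\gamma\|\Gamma\|.
$$
By Lemma \ref{com}, $\gamma\|\Gamma\|\le2\Omega(1/m)\max\{\|\Gamma\|,m\Delta(\Gamma)\}$. Since $\gamma>2\Omega(1/m)$, this proves \eqref{adv}.

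{\it Step 2.} We find a space $\K=\C^{dN}\otimes\C^D$ and vectors $u_U,v_V\in\K$ such that
\begin{equation}\label{fac}
\big((O_U-O_V)v_V,u_U\big)=1,\quad\|u_U\|^2\le m,\quad\|v_V\|^2\le m,\qquad U\in\X,~V\in\Y.
\end{equation}
Here and below $O_U$ stands for $O_U\otimes I$.

Consider all families of numbers $(c_{UV},a_U,b_V)$ such that $c_{UV}=((O_U-O_V)v_V,u_U)$, $a_U\ge\|u_U\|^2$ and $b_V\ge\|v_V\|^2$ for some $D$ and some vectors. Taking direct sums, we see that they form a convex cone. It is closed, because $D=dN\operatorname{card}(\X\cup\Y)$ always suffices. If \eqref{fac} has no solution, some functional
$$
\sum_Us_Ua_U+\sum_Vt_Vb_V-2\re\sum_{U,V}\Lambda_{UV}c_{UV}
$$
is nonnegative on the cone and negative at $c_{UV}=1$, $a_U=b_V=m$. The numbers $s_U$, $t_V$ are nonnegative, and a small increase makes them positive. Put $\Gamma_{UV}=\Lambda_{UV}(s_Ut_V)^{-1/2}$. Nonnegativity on the cone implies that $\Delta(\Gamma)\le1$. By \eqref{adv},
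$$
2\re\sum\Lambda_{UV}\le2m\Big(\sum s_U\Big)^{1/2}\Big(\sum t_V\Big)^{1/2}\le m\Big(\sum s_U+\sum t_V\Big),
$$
which is a contradiction.

{\it Step 3.} In the space $\C\oplus\K\oplus\K$ put
$$
e=(1,0,0),\qquad\xi_V=(6m)^{-1/2}(0,v_V,O_Vv_V),\qquad\eta_U=(6m)^{1/2}(0,O_U^*u_U,-u_U).
$$
By \eqref{fac}, $(\xi_V,\eta_U)=1$, $\|\xi_V\|^2\le1/3$ and $\|\eta_U\|^2\le12m^2$. Let $S$ be equal to $I$ on the span of the vectors $e+\xi_V$, $V\in\Y$, and to $-I$ on its orthogonal complement. For a tuple $W$, put
$$
R_W=1\oplus\begin{pmatrix}0&O_W^*\\O_W&0\end{pmatrix},\qquad Z_W=R_WS,\qquad
P(W)=\Big\|\frac1{8m}\sum_{k=0}^{8m-1}Z_W^ke\Big\|^2.
$$
One query applies $Z_W$ to any chosen summands of a direct sum. So $8m$ queries suffice to produce the vector $(8m)^{-1/2}\bigoplus_{k<8m}Z_W^ke$. Measuring the projection onto the vectors with equal summands, we obtain an event of probability $P(W)$. We answer ``$\Y$'' if it occurs and ``$\X$'' otherwise.

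If $V\in\Y$, the unitary operator $Z_V$ fixes $e+\xi_V$, and so $P(V)\ge\|e+\xi_V\|^{-2}\ge3/4$.

If $U\in\X$, the vector $w=e-\eta_U$ is orthogonal to every $e+\xi_V$. Hence $Sw=-w$. Also $R_Uw=e+\eta_U$. Thus $w-Z_Uw=2e$, the sum defining $P(U)$ telescopes, and $P(U)\le\|w\|^2/(8m)^2\le13/64<1/4$. $\bl$

\medskip

{\bf Proof of Theorem \ref{Q}.} Suppose that $\max_j\|U_j-V_j\|\le1/(2n)$. The final vectors of an algorithm with $n$ queries on the inputs $U$ and $V$ are at distance at most $1/2$; this is the hybrid argument of \cite{BBBV}. Hence $\sum_k|p_k(U)-p_k(V)|\le1$, that is, $\sum_k\min\{p_k(U),p_k(V)\}\ge1/2$. The error is therefore at least $\frac14|\f(U)-\f(V)|$. For a suitable $\psi$ this is $\frac14\|f(U)-f(V)\|$. The lower estimate now follows from \eqref{dbl}.

For the upper estimate, fix $N$, $\psi$ and a positive integer $m$, and put $\omega=\Omega(1/m)$. By \eqref{dbl}, the oscillation of $\f$ is at most $\Omega(2)\le4m\omega$. In particular, we may suppose that $\omega>0$. Let $q=3/2$, let $l$ be the least nonnegative integer with $q^l\ge m$, and put
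$$
\gamma_k=5q^k\omega,\qquad m_k=\lceil mq^{-k}\rceil\le3mq^{-k},\qquad0\le k\le l.
$$
By \eqref{dbl}, $2\Omega(1/m_k)\le4q^k\omega<\gamma_k$.

First let the input belong to a fixed finite set of tuples. Start with an interval of length $3\gamma_l$ containing the range of $\f$, and perform the stages $k=l,l-1,\dots,0$. At stage $k$ the current interval has length $3\gamma_k$; let $[c,c+\gamma_k]$ be its middle third. Apply Lemma \ref{test}, with $m_k$ in place of $m$, to the sets of inputs $\X=\{\f\ge c+\gamma_k\}$ and $\Y=\{\f\le c\}$. Repeat the test $6k+1$ times. Discard the right third if most answers are ``$\Y$'', and the left third otherwise. The remaining interval has length $2\gamma_k$, which equals $3\gamma_{k-1}$ if $k\ge1$. After stage $0$, output its midpoint.

The point $\f(U)$ is discarded at stage $k$ only if $U\in\X\cup\Y$ and the majority is wrong. The probability of this is at most $(3/4)^{3k}\le2^{-k}$, and in that case the output is within $3\gamma_k$ of $\f(U)$. So the error and the number of queries do not exceed, respectively,
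$$
\gamma_0+\sum_{k}3\cdot2^{-k}\gamma_k\le65\,\omega\qquad\mbox{and}\qquad\sum_k8(6k+1)m_k\le1000\,m .
$$

Now take for the finite set an $\e$-net in the compact set of all tuples on $\C^N$. Moving the input by $\e$ changes the output distribution by at most $2000m\e$ in $\ell^1$. The outputs lie in a fixed bounded interval, and $\f$ is uniformly continuous. Thus for small $\e$ the error on all tuples is at most $66\,\omega$.

We have shown that $Q_{1000m}(f)\le66\,\Omega(1/m)$. Together with \eqref{dbl}, this gives the result for $n\ge1000$. For smaller $n$ a constant output suffices, since its error can be made at most $\Omega(2)$. $\bl$

\medskip

The lower estimates in Theorems \ref{main} and \ref{sharp} rest on the following observation. Spectral measures transfer an approximation in many variables to an approximation along a line of operators, with no loss in the type.

\begin{lem}\label{inv}
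Let $f:\R\to\R$ be continuous. Let $A$ and $K$ be Hermitian matrices with $\|K\|\le1$, let $\psi$ be a unit vector, and put $\f(s)=(f(A+sK)\psi,\psi)$. Then for every $h$,
$$
\dist_{L^\infty}(h\circ\f,\B_\s^1)\le\E_\s(f).
$$
\end{lem}

{\bf Proof.} Let $\mu_s$ be the spectral measure of $A+sK$ at the vector $\psi$, and let $\mu_s^N$ be its $N$th Cartesian power. For $G\in\B_\s^N$ put $G^\flat(s)=\int G\,d\mu_s^N$. Clearly, $\|G^\flat\|_\infty\le\|G\|_\infty$. We claim that $G^\flat\in\B_\s^1$.

If $G(x)=e^{{\rm i}\xi\cdot x}$, then
$$
G^\flat(s)=\prod_{j=1}^N\big(e^{{\rm i}\xi_j(A+sK)}\psi,\psi\big).
$$
Since $\|e^{{\rm i}T}\|\le e^{\|\im T\|}$, this entire function is bounded by $\exp(|\im s|\sum|\xi_j|)$. By \eqref{PW}, the claim holds whenever the Fourier transform of $G$ is integrable. In general, apply this to $G(x)\chi(\e x)\in\B^N_{\s+\e}$, where $\chi\in\B_1^N$ is a Schwartz function with $\chi(0)=1$, and let $\e\to0$.

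Let $G_N\in\B_\s^N$ be a best approximation to $h\circ f_N$. It exists by compactness, and $\|G_N\|_\infty\le2\|h\|_\infty$. With respect to $\mu_s^N$, the function $f_N$ has mean $\f(s)$ and variance at most $\|f(A+sK)\|^2/N$. Therefore
$$
|G_N^\flat(s)-h(\f(s))|\le\E_\s(f)+N^{-1/2}\|f(A+sK)\|.
$$
A limit point of the sequence $G_N^\flat$ is the required approximant. $\bl$

\medskip

{\bf Proof of Theorem \ref{main}.} In the notation of Lemma \ref{inv}, let $\omega=|\f(1/\s)-\f(0)|$. Choose $h$ with $\|h\|_\infty\le\omega/2$ and $|h(\f(1/\s))-h(\f(0))|=\omega$. Take $G\in\B_\s^1$ within $\E_\s(f)$ of $h\circ\f$. By Bernstein's inequality,
$$
\omega-2\E_\s(f)\le|G(1/\s)-G(0)|\le\|G\|_\infty\le\frac\omega2+\E_\s(f).
$$
Thus $\omega\le6\E_\s(f)$. The supremum over $A$, $K$ and $\psi$ gives the lower estimate.

For the upper estimate we may suppose that $0<\Omega_f(1/\s)<\infty$. Fix $N$ and $r>0$. Take an integer $n\ge\s r$, put $\tau=\s/(2n)$, and define $F(e^{{\rm i}\tau x})=f(x)$ on the arc $\fF=\{e^{{\rm i}\tau x}:|x|\le r\}$. Unitary matrices $U$, $V$ with spectra in $\fF$ are within $1/2$ of $I$, so the power series of the logarithm gives $\|\log U-\log V\|\le2\|U-V\|$. Hence
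$$
\Omega_{F,\fF}(1/n)\le\Omega_f(4/\s)\le4\,\Omega_f(1/\s).
$$
Apply Theorem \ref{Q} with $\psi=N^{-1/2}(1,\dots,1)$, and run the algorithm on $U=\operatorname{diag}\{e^{{\rm i}\tau x_j}\}$. For $x\in[-r,r]^N$ we have $(F(U)\psi,\psi)=f_N(x)$. As in the polynomial method \cite{BBCMW}, the output probabilities are trigonometric polynomials in $\tau x$ of total degree at most $2n$, and they are defined for all $x\in\R^N$. We obtain finitely many numbers $y_k$ and functions $p_k\in\B_\s^N$ such that $p_k\ge0$ and $\sum p_k=1$ on $\R^N$, while
\begin{equation}\label{part}
\sum_kp_k(x)\,|y_k-f_N(x)|\le\const\Omega_f(1/\s),\qquad x\in[-r,r]^N.
\end{equation}
The function $\sum_kh(y_k)p_k\in\B_\s^N$ is bounded by $\|h\|_\infty$, and on $[-r,r]^N$ it is within $\const\Omega_f(1/\s)$ of $h\circ f_N$. It remains to let $r\to\infty$ and use compactness. $\bl$

\medskip

{\bf Proof of Theorem \ref{sharp}.} {\it Step 1: the lower estimate.} Suppose that $\s_k\to\infty$ and $\s_k\E_{\s_k}(f)\to\ell<\infty$. Let $\f$ be as in Lemma \ref{inv}. By Theorem \ref{main}, $\omega_\f(1/\s_k)=O(1/\s_k)$, so $\f$ is Lipschitz. It suffices to show that $|\f'|\le2\ell/\pi$ at every point of differentiability. After a change of $A$, the point is $0$. Suppose that $a=\f'(0)\ne0$.

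Put $\zeta(t)=\dist(t,2\pi\Z)$, fix $\lambda>1$, and let
$$
h_k(t)=\frac{|a|}{\lambda\s_k}\,\zeta\Big(\frac{\lambda\s_k(t-\f(0))}a\Big).
$$
The functions $s\mapsto\s_kh_k(\f(s/\s_k))$ are uniformly bounded and tend to $|a|\lambda^{-1}\zeta(\lambda s)$. By Lemma \ref{inv} and compactness, the limit is within $\ell$ of some $G\in\B_1^1$. Averaging over translations by multiples of $2\pi/\lambda$, we may suppose that $G$ has period $2\pi/\lambda$. Then $G$ is constant, because $\lambda>1$. Therefore $\ell\ge\pi|a|/(2\lambda)$, and we let $\lambda\to1$.

{\it Step 2: a factorization.} Let $f\in\B_\tau^1$ be real and let $L>\|f\|_\OL$. Consider the divided difference $\mathfrak Df(x,y)=\int_0^1f'(tx+(1-t)y)\,dt$. We use the following known fact \cite[\S\S\,2.2, 3.3]{AP3}: there are weakly continuous functions $a,b:\R\to\ell^2$ such that
$$
\mathfrak Df(x,y)=(a(x),b(y)),\qquad\|a(x)\|^2\le\|f\|_\OL,\quad\|b(y)\|^2\le\|f\|_\OL.
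$$
Let $\rho$ be the de la Vall\'ee Poussin kernel whose Fourier transform is $1$ on $[-2\tau,2\tau]$ and vanishes outside $[-\nu,\nu]$. Then $\|\rho\|_{L^1}\to1$ as $\nu\to\infty$. Since $\mathfrak Df\in\B_\tau^2$, the factorization survives when $a$ and $b$ are replaced with $a*\rho$ and $b*\rho$. After this replacement, put $c(x)=\e(e^{{\rm i}x},e^{{\rm i}\sqrt2x})$ and
$$
u=\Big(\frac{a+b}2\oplus c\Big)\oplus\Big(\frac{a-b}2\oplus c\Big),\qquad J=I\oplus(-I).
$$
Take $\nu$ large and $\e>0$ small. Then $u$ is an injective map into a Hilbert space $\K$, and it extends to an entire function with $\|u(z)\|\le L^{1/2}e^{\nu|\im z|}$. As $\mathfrak Df$ is real and symmetric, $(Ju(x),u(y))=\mathfrak Df(x,y)$ on $\R^2$.

For $x\in\R^N$ put ${\bf u}_x=N^{-1/2}\bigoplus_ju(x_j)\in\K^N$ and $H_x=\bigoplus_jx_jJ$. Then $\|{\bf u}_x\|^2\le L$ and
\begin{equation}\label{id}
\big((H_x-H_y){\bf u}_x,{\bf u}_y\big)=f_N(x)-f_N(y).
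\end{equation}

{\it Step 3: $f_N$ as an eigenvalue.} We use a variant of the lurking isometry argument \cite{AM}. Let $0<\kappa<1/L$. In the Fock space $\bigoplus_{k\ge0}(\K^N)^{\otimes k}$, with vacuum vector $e$, put
$$
w_x=\bigoplus_{k\ge0}\kappa^{k/2}{\bf u}_x^{\otimes k}.
$$
Let $\widetilde H_x$ annihilate $e$ and act as $H_x$ on the first tensor factor of every other summand. Summing a geometric series, we deduce from \eqref{id} that
\begin{equation}\label{fock}
\big((\widetilde H_x-\widetilde H_y)w_x,w_y\big)=\kappa\big(f_N(x)-f_N(y)\big)(w_x,w_y).
\end{equation}

Let $\Sigma\subset\R^N$ be finite. The vectors $w_x$, $x\in\Sigma$, are linearly independent. Indeed, choose $v$ so that the numbers $({\bf u}_x,v)$ are distinct; pairing with the vectors $v^{\otimes k}$ then gives a Vandermonde matrix. On their span define $M_0w_x=(\kappa f_N(x)I-\widetilde H_x)w_x$. By \eqref{fock}, $M_0$ is symmetric. If $P$ is the orthogonal projection onto the span, then $M=M_0P+(M_0P)^*-PM_0P$ is a bounded self-adjoint extension of $M_0$. Thus
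\begin{equation}\label{eig}
(M+\widetilde H_x)w_x=\kappa f_N(x)w_x,\qquad(w_x,e)=1,\qquad x\in\Sigma.
\end{equation}

{\it Step 4: the approximant.} Only the values of $h$ on $[-\|f\|_\infty,\|f\|_\infty]$ matter. Subtracting $h(0)$ and extending by reflections, we may suppose that $h$ is periodic and $\|h\|_\infty\le\|f\|_\infty$. By the Favard--Akhiezer--Krein theorem \cite{A}, for every $\Lambda>0$ there is a trigonometric polynomial $p$ with frequencies in $[-\Lambda,\Lambda]$ such that $\|h-p\|_\infty\le\pi/(2\Lambda)$. Let $w_x^{(l)}$ be the part of $w_x$ with $k\le l$, and put
$$
G(x)=\Big(p\big(\kappa^{-1}(M+\widetilde H_x)\big)w_x^{(l)},e\Big).
$$
For real $t$ and $z\in\C^N$ we have $\|e^{{\rm i}t(M+\widetilde H_z)}\|\le\exp(|t|\max_j|\im z_j|)$. So $G\in\B^N_{\Lambda/\kappa+l\nu}$ by \eqref{PW}. Put $C=\|p\|_\infty(1-\kappa L)^{-1/2}$. Then $\|G\|_\infty\le C$, and \eqref{eig} gives $|G-p\circ f_N|\le C(\kappa L)^{l/2}$ on $\Sigma$.

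These bounds do not depend on $\Sigma$. Letting $\Sigma$ increase to a dense set and using compactness, we obtain
$$
\E_{\Lambda/\kappa+l\nu}(f)\le\frac\pi{2\Lambda}+\Big(\|f\|_\infty+\frac\pi{2\Lambda}\Big)\frac{(\kappa L)^{l/2}}{(1-\kappa L)^{1/2}}.
$$
The choice $l=[\sqrt\s\,]$, $\Lambda=\kappa(\s-l\nu)$ gives $\limsup\s\E_\s(f)\le\pi/(2\kappa)$. Since $1/\kappa$ can be taken arbitrarily close to $\|f\|_\OL$, the theorem is proved for $f\in\B_\tau^1$.

{\it Step 5: the closure.} Let $0<\e<1$ and $f=f^0+f^1$, where $f^0\in\B_\tau^1$ is real and $\|f^1\|_\OL\le\e^2$. Take $p_k$ and $y_k$ from \eqref{part} for the function $f^1$ and the type $\e\s$. Let $G_k\in\B^N_{(1-\e)\s}$ be a best approximation to $h(f^0_N+y_k)$. The function $\sum p_kG_k\in\B_\s^N$ is bounded by $2\|h\|_\infty$. Comparing it with $h\circ f_N$ on $[-r,r]^N$ and letting $r\to\infty$, we get
$$
\E_\s(f)\le\E_{(1-\e)\s}(f^0)+\const\e/\s .
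$$
Multiply by $\s$, let $\s\to\infty$, and then let $\e\to0$. $\bl$

\medskip

{\bf Proof of Theorem \ref{circle}.} If $U$ and $V$ are unitary and $\|U-V\|\le2/(\pi n)$, then $V=e^{{\rm i}K/n}U$ for a Hermitian $K$ with $\|K\|\le1$. The function $s\mapsto((e^{{\rm i}sK}U)^k\psi,\psi)$ belongs to $\B^1_{|k|}$. So the proofs of Lemma \ref{inv} and of the lower estimate in Theorem \ref{main} apply to the path $e^{{\rm i}sK}U$, and they give $\Omega_{f,\T}(2/(\pi n))\le6E_n$. The sequence $E_n$ is nonincreasing and bounded by $\Omega_{f,\T}(2)$. In view of \eqref{dbl} and Theorem \ref{Q}, it remains to check that
$$
E_{2n}\le T_n\le Q_n(f)\qquad\mbox{and}\qquad E_{2n}\le S_n\le Q_n(f).
$$

On diagonal inputs, the mean value of $h$ of the output is a trigonometric polynomial of total degree at most $2n$. Hence $E_{2n}\le T_n$. Next, $N^{-1}\operatorname{trace}f(U)=(f(U\otimes I)\psi,\psi)$ for $\psi=N^{-1/2}\sum e_j\otimes e_j$. Hence $T_n\le Q_n(f)$.

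In case (iii), the mean value of $h$ of the output is a multilinear polynomial in the $b_{jk}$ of degree at most $2n$. Average it over independent signs $b_{jk}$ with means $\re z_j$. The result is a trigonometric polynomial in $z$ of total degree at most $2n$. By the law of large numbers, its distance from $h\circ f_N$ is at most the error of the algorithm plus a term that tends to $0$ as $M\to\infty$. Hence $E_{2n}\le S_n$.

Finally, let $\psi_0=M^{-1/2}(1,\dots,1)$, let $P$ be the orthogonal projection onto $\C\psi_0$, and put $B_j=\operatorname{diag}\{b_{jk}\}_k$. A query to the Grover operator $U=\bigoplus_j(2P-I)B_j$ costs one query to $\operatorname{diag}\{b_{jk}\}$. We have
$$
\re\big((2P-I)B_j\big)\psi_0=PB_j\psi_0=\Big(\frac1M\sum_kb_{jk}\Big)\psi_0.
$$
So the quantity in (iii) is $(f(U)\psi,\psi)$ for $\psi=N^{-1/2}\bigoplus_j\psi_0$, and $S_n\le Q_n(f)$. $\bl$

\medskip

{\bf Remark.} Theorem \ref{Q} covers any number of commuting operators, but the scalar description is proved here only for functions of one operator. Lemma \ref{inv} uses the whole line $A+sK$, and the line through two commuting tuples need not consist of commuting tuples. We also do not know whether the limit formula of Theorem \ref{sharp} holds for every operator Lipschitz function. Theorems \ref{Q} and \ref{circle} count queries only and say nothing about the cost of the operators $W_j$.

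\footnotesize

\begin{thebibliography}{BBCMW}

\bibitem[AM]{AM} J. Agler and J.E. McCarthy, {\it Pick interpolation and Hilbert function spaces}, Amer. Math. Soc., 2002.

\bibitem[A]{A} N.I. Akhiezer, {\it Theory of approximation}, Ungar, 1956.

\bibitem[AP1]{AP1} A.B. Aleksandrov and V.V. Peller, {\it Operator H\"older--Zygmund functions}, Adv. Math. {\bf224} (2010), 910--966.

\bibitem[AP2]{AP2} A.B. Aleksandrov and V.V. Peller, {\it Estimates of operator moduli of continuity}, J. Funct. Anal. {\bf261} (2011), 2741--2796.

\bibitem[AP3]{AP3} A.B. Aleksandrov and V.V. Peller, {\it Operator Lipschitz functions}, Russian Math. Surveys {\bf71} (2016), 605--702.

\bibitem[BBCMW]{BBCMW} R. Beals, H. Buhrman, R. Cleve, M. Mosca and R. de Wolf, {\it Quantum lower bounds by polynomials}, J. ACM {\bf48} (2001), 778--797.

\bibitem[B]{B} A. Belovs, {\it Variations on quantum adversary}, arXiv:1504.06943.

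\bibitem[BBBV]{BBBV} C.H. Bennett, E. Bernstein, G. Brassard and U. Vazirani, {\it Strengths and weaknesses of quantum computing}, SIAM J. Comput. {\bf26} (1997), 1510--1523.

\bibitem[BHSW]{BHSW} J. Blanchet, Y. Hamoudi, M. Szegedy and G. Wang, {\it Quantum speedup of non-linear Monte Carlo problems}, preprint, 2025.

\bibitem[CPSZ]{CPSZ} M. Caspers, D. Potapov, F. Sukochev and D. Zanin, {\it Weak type commutator and Lipschitz estimates: resolution of the Nazarov--Peller conjecture}, Amer. J. Math. {\bf141} (2019), 593--610.

\bibitem[DL]{DL} D.L. Donoho and R.C. Liu, {\it Geometrizing rates of convergence, II}, Ann. Statist. {\bf19} (1991), 633--667.

\bibitem[DW]{DW} A. Drucker and R. de Wolf, {\it Uniform approximation by (quantum) polynomials}, Quantum Inf. Comput. {\bf11} (2011), 215--225.

\bibitem[F]{F} Yu.B. Farforovskaya, {\it An example of a Lipschitz function of self-adjoint operators that gives a nonnuclear increment under a nuclear perturbation}, Zap. Nauchn. Sem. LOMI {\bf30} (1972), 146--153.

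\bibitem[GSLW]{GSLW} A. Gily\'en, Y. Su, G.H. Low and N. Wiebe, {\it Quantum singular value transformation and beyond}, arXiv:1806.01838.

\bibitem[L]{L} L. Laneve, {\it An adversary bound for quantum signal processing}, arXiv:2506.20484.

\bibitem[LMRSS]{LMRSS} T. Lee, R. Mittal, B.W. Reichardt, R. \v Spalek and M. Szegedy, {\it Quantum query complexity of state conversion}, Proc. FOCS 2011, 344--353.

\bibitem[MS]{MS} A. Montanaro and C. Shao, {\it Quantum and classical query complexities of functions of matrices}, arXiv:2311.06999.

\bibitem[NP]{NP} F. Nazarov and V. Peller, {\it Lipschitz functions of perturbed operators}, C. R. Math. Acad. Sci. Paris {\bf347} (2009), 857--862.

\bibitem[P1]{P1} V.V. Peller, {\it Hankel operators in the perturbation theory of unitary and self-adjoint operators}, Funct. Anal. Appl. {\bf19} (1985), 111--123.

\bibitem[P2]{P2} V.V. Peller, {\it Hankel operators in the perturbation theory of unbounded self-adjoint operators}, in: Analysis and partial differential equations, Dekker, 1990, 529--544.

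\bibitem[PS]{PS} D. Potapov and F. Sukochev, {\it Operator-Lipschitz functions in Schatten--von Neumann classes}, Acta Math. {\bf207} (2011), 375--389.

\bibitem[R]{R} B.W. Reichardt, {\it Reflections for quantum query algorithms}, Proc. SODA 2011, 560--569.

\end{thebibliography}

\end{document}
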